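\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\VV}{\mathscr{V}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\WW}{\mathscr{W}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Removing fixed points from the monopole cobordism]{Removing fixed points from the $PU(N)$ monopole cobordism}
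\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $PU(N)$ monopole cobordism is meant to relate Kronheimer's higher rank Donaldson invariants to the Seiberg-Witten invariants. Zentner gave evidence that its fixed loci of $U(n)$ monopoles, $n\geq 2$, do not contribute. We prove that for $b_2^+\geq 2$ an equivariant perturbation removes these loci from all levels of the Uhlenbeck compactification, together with all abelian loci whose Seiberg-Witten invariant is zero. It follows that a four-manifold with vanishing Seiberg-Witten invariants has vanishing Donaldson invariants in every rank. No gluing theory for non-abelian monopoles is needed, and no assumption on the fundamental group or on simple type.
\end{abstract}

\maketitle

\section*{Introduction}

Witten's conjecture \cite{W} expresses the Donaldson invariants of a four-manifold $X$ through its Seiberg-Witten invariants. Mari\~no and Moore \cite{MM} predicted a similar formula for the $PU(N)$ instanton invariants, which were later constructed by Kronheimer \cite{K}, see also \cite{Cu,DX}. For $N=2$ the conjecture is approached through the moduli space of $PU(2)$ monopoles, following Pidstrigach and Tyurin \cite{PT}, Okonek and Teleman \cite{OT}, and Feehan and Leness \cite{FL1,FL2}.

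Zentner \cite{Z} set up this approach for arbitrary $N$. The circle acts on the moduli space of $PU(N)$ monopoles in a bundle $E$. He showed that a fixed point is either an instanton, or the sum of a $U(n)$ monopole in a proper summand $F\subset E$ and an instanton in $F^\perp$. Only $n=1$ leads to Seiberg-Witten theory, so the loci with $n\geq 2$ ought to be irrelevant. He supported this in two ways. Under compactness and irreducibility assumptions that he does not expect to hold in general, the $U(n)$ moduli space is null-cobordant. On a K\"ahler surface it is emptied by any non-zero holomorphic two-form. Both statements concern the $U(n)$ equations by themselves, and neither perturbation is extended to the $PU(N)$ equations.
\\

We prove three results. First, on \emph{every} four-manifold with $b_2^+>0$, a large harmonic self-dual form empties the $U(n)$ moduli space, $n\geq 2$, with all its Uhlenbeck strata (Theorem \ref{empty}).

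Second, for $b_2^+\geq 2$ the unwanted loci can be removed from the $PU(N)$ moduli space itself (Theorem \ref{main}). We construct an equivariant perturbation, compatible with Uhlenbeck compactness, whose only fixed points are the instantons and the original loci with $n=1$ and \emph{non-zero} Seiberg-Witten invariant. To dispose of the other abelian loci we adjoin an equation $z^m=0$ in one complex variable, which multiplies all counts by $m$.

Third, we carry out the cobordism argument. Each instanton invariant is a sum of terms indexed by Seiberg-Witten basic classes (Theorem \ref{formula}). In particular:
\begin{quote}
\emph{If $b_2^+(X)\geq 2$ and the Seiberg-Witten invariants of $X$ vanish, then the $PU(N)$ instanton invariants of $X$ vanish for all $N\geq 2$.}
\end{quote}
We do not evaluate the remaining terms. Thus the formula of Mari\~no and Moore is not proved here, and neither is the converse of the last statement.
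\\

For $N=2$, the irrelevance of non-basic classes is part of the multiplicity conjecture of Feehan, Kronheimer, Leness and Mrowka \cite{FKLM}. It follows from the more precise cobordism formula of \cite{FL2}, which is proved there under a hypothesis on local gluing maps. For algebraic surfaces with $p_g>0$ there is a sheaf-theoretic rank reduction due to Mochizuki \cite{Mo}, in which pairs of rank at least two do not contribute. Kool, Manschot and Thomas \cite{KMT} recently gave an algebraic version of the $PU(N)$ monopole theory. For general smooth four-manifolds and $N\geq 3$ we know of no result of this kind beyond \cite{Z}. Among our tools, perturbation by a large closed form goes back to Taubes \cite{Ta}, holonomy along submersive families of paths is taken from \cite{K}, and finite-dimensional approximation from Bauer and Furuta \cite{BF}. The computation at the instanton end follows \cite{PT,FL1}.

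Section 1 introduces a compact space containing all levels at once, and a class of perturbations which are continuous on it. Section 2 treats the $U(n)$ equations. In Section 3 the resulting perturbations are assembled by induction on $n$. Section 4 draws the consequences for the instanton invariants.

\section{Preliminaries, compactness and perturbations}

Throughout, $X$ is a closed connected oriented Riemannian four-manifold, and $\s$ is a $Spin^c$ structure with spinor bundles $S^\pm$ and a fixed $Spin^c$ connection. Unless stated otherwise, $\norm{\cdot}$ and $\ip{\cdot,\cdot}$ refer to $L^2$.

\subsection{The monopole equations}
Let $F$ be a Hermitian bundle of rank $n$. For $\Psi\in S^+\otimes F$ let $P$ and $Q$ be the orthogonal projections of $\Psi\Psi^*$ to $\mathfrak{sl}(S^+)\otimes\mathfrak{sl}(F)$ and $\mathfrak{sl}(S^+)\otimes\id$, and put $\mu_{0,\tau}(\Psi)=P+\tau Q$. As in \cite{Z}, for $\tau\in[0,1]$ and $\eta\in\Omega^2_+(X;i\R)$ we write $M_{\s,F}(\tau,\eta)$ for the moduli space of solutions of
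\begin{equation}\label{un}
D_A\Psi=0\ ,\qquad \gamma(F_A^+)-\mu_{0,\tau}(\Psi)=\gamma(\eta)\,\id\ .
\end{equation}
Clifford multiplication on two-forms is normalised so that
\begin{equation}\label{weitz}
D_A^*D_A=\nabla_A^*\nabla_A+\mathcal R+\gamma(F_A^+)\ ,
\end{equation}
where $\mathcal R$ is a fixed endomorphism of $S^+$.

\begin{lemma}\label{proper}
If $n\geq 2$ then $\abs{P}^2\geq\frac14\abs{\Psi}^4$.
\end{lemma}
\begin{proof}
Let $a,b$ be the singular values of $\Psi\in\C^2\otimes\C^n$. The component of $\Psi\Psi^*$ in $\id\otimes\mathfrak{gl}(\C^n)$ has square norm $\frac12(a^4+b^4)$, and $\abs Q^2=\frac1{2n}(a^2-b^2)^2$. Subtract these from $\abs{\Psi\Psi^*}^2=(a^2+b^2)^2$.
\end{proof}

Now fix a Hermitian bundle $E$ of rank $N\geq2$ with $c_1(E)=w$, and a connection $\theta$ in $\det E$. For $k\geq0$ let $E_{-k}$ have the same rank and determinant, and second Chern number smaller by $k$. A \emph{configuration} of level $k$ is a triple $c=(A,\Psi,z)$, where $A$ is a unitary connection in $E_{-k}$ inducing $\theta$, $\Psi$ is a section of $S^+\otimes E_{-k}$, and $z\in\C$. For an integer $m\geq 1$, to be chosen later, we put
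\[
\FF(c)=\big(D_A\Psi,\ \gamma((F_A^+)_0)-\mu_{0,0}(\Psi),\ z^m\big)\ .
\]
The zeros of $\FF$ are the $PU(N)$ monopoles. Equations are always considered for configurations of class $L^8_1\subset C^0$, but perturbations will be defined on all continuous configurations. An inequality such as $\abs{\FF(c)}\leq R$ is meant pointwise for each of the three components.

An \emph{isomorphism} is a unitary bundle isomorphism of constant determinant; it does not move $z$. Isomorphism classes are thus the orbits of the circle action of \cite{Z} on configurations modulo determinant one gauge transformations. We write $F(c)$ for the smallest $A$-parallel subbundle such that $\Psi$ is a section of $S^+\otimes F(c)$. If $\rk F(c)=N$ then $c$ has no automorphism other than the identity, so its circle orbit is free. Otherwise $c$ has automorphisms of every determinant, given by scalars on $F(c)^\perp$, and is a fixed point.

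\subsection{Uniform bounds}

\begin{lemma}\label{bound}
For every $R$ there is a constant $C$, independent of the level, such that:
\begin{enumerate}
\item if $\abs{\FF(c)}\leq R$ then $\abs\Psi\leq C$;
\item if $\abs{F_A^+}\leq R$, $\abs{D_A\Psi}\leq R$ and $\norm\Psi=1$ then $\abs\Psi\leq C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $u=\abs\Psi^2$. Pairing (\ref{weitz}) with non-negative multiples of $\Psi$ gives the weak inequality
\[
\tfrac12\Delta u+\big((\mathcal R+\gamma(F_A^+))\Psi,\Psi\big)\leq\abs{D_A\Psi}^2+d^*\beta\ ,\qquad\abs\beta\leq C\abs{D_A\Psi}\abs\Psi\ .
\]
The operator $(\Delta+1)^{-1}$ preserves positivity and is bounded from $L^3$ to $C^0$, and $(\Delta+1)^{-1}d^*$ is bounded from $L^\infty$ to $C^0$. In case (1), Lemma \ref{proper} gives $(\Delta+1)u\leq C+2d^*\beta$, hence $\sup u\leq C(1+\sup u^{1/2})$. In case (2) we get $\sup u\leq C(1+\norm u_{L^3}+\sup u^{1/2})$, and $\norm u_{L^3}\leq\sup u^{2/3}$.
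\end{proof}

\subsection{A compact space of configurations}
The following notion forgets the position of the bubbles.

\begin{definition}\label{conv}
We write $c_j\to c$ if the spinors $\Psi_j$ are uniformly bounded and, after applying isomorphisms defined outside a finite set $\mathbf x\subset X$, the $c_j$ converge to $c$ in $C^0_{loc}(X\setminus\mathbf x)$. We denote by $K_R$ the set of isomorphism classes of configurations of all levels with $\abs{\FF(c)}\leq R$.
\end{definition}

On $K_R$ we have a uniform bound on $F_A^+$. By the Chern-Weil formula $\norm{F_A}$ is bounded too, and only finitely many levels occur. We use Uhlenbeck's theorems \cite{U1,U2} in the following form, compare \cite[Proposition 11]{K}. A sequence of connections of level $k$ with $F^+$ uniformly bounded has a subsequence which converges, up to isomorphism and weakly in $L^8_{1,loc}(X\setminus\mathbf x)$, to an $L^8_1$ connection of some level $k'\geq k$. Here $\mathbf x$ consists of at most $k'-k$ \emph{bubble points}, at which the energy concentrates.

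For a sequence in $K_R$ both $\Psi_j$ and $D_{A_j}\Psi_j$ are uniformly bounded. Hence the spinors subconverge in the same sense, and the limit extends over $\mathbf x$ in $L^8_1$. Whenever $c_j\to c$ with $c_j\in K_R$, the $\FF(c_j)$ converge to $\FF(c)$ as distributions on $X\setminus\mathbf x$, and so weakly in $L^2$. Thus every sequence in $K_R$ has a subsequence converging in $K_R$. If the $\FF(c_j)$ converge strongly in $L^2$, then they do so in $L^8$. In that case elliptic estimates in Coulomb gauge make the convergence strong in $L^8_1$ away from the bubble points.

To obtain a metric on $K_R$ we use holonomy. A \emph{family of paths} is a smooth map $\xi:[0,1]\times B\to X$, with $B\subset X$ an open ball, such that $\xi(1,x)=x$ and each $\xi(t,\cdot)$ is a local diffeomorphism. Every smooth path belongs to such a family, and every loop to a family of loops. Since $\xi$ is a submersion, the path $\xi(\cdot,x)$ misses a given finite set for almost all $x$. Let $H_\xi(x)$ be the parallel transport of $A$ along this path. For a smooth compactly supported section $\varphi$ of $\xi(0,\cdot)^*(S^+)^*$ we define the \emph{transported spinor}
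\[
e(c)(x)=H_\xi(x)\big((\varphi(x)\otimes\id)\,\Psi(\xi(0,x))\big)\ .
\]
It is a continuous section of $F(c)$. The transported spinors span every fibre of $F(c)$, and their linear span is a $C^\infty(X)$-module. This span is therefore dense in the continuous sections of $F(c)$.

The \emph{test functions} are the real and imaginary parts of $z$, of $\ip{e(c),e'(c)}$, and of $\int_B\rho\,\tr H_\xi$, for families of loops $\xi$ and $\rho\in C^\infty_c(B)$. Transported spinors and test functions are smooth on the Banach space of continuous configurations, with all derivatives bounded on bounded sets. If $c_j\to c$, then by dominated convergence $e(c_j)\to e(c)$ in $L^2$, and the test functions converge.

\begin{prop}\label{compact}
Countably many test functions embed $K_R$ as a compact subset of $\R^{\mathbb N}$. A sequence tends to $c$ in this topology if and only if every subsequence has a further subsequence with $c_j\to c$.
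\end{prop}
\begin{proof}
By the above it suffices to show that a countable dense set of data $\xi,\varphi,\rho$ separates points. Suppose these test functions agree at $c$ and $c'$, and fix $x\in X$. By continuity the two holonomy representations at $x$ have the same character, and the components of the spinors, transported to $x$ along arbitrary paths, have the same inner products. The second fact gives an isometry $F(c)_x\to F(c')_x$ which matches these vectors, and hence intertwines the holonomies. Unitary representations are determined by their characters, so it extends to an intertwining isometry of the whole fibres. Parallel transport yields a bundle isometry taking $c$ to $c'$. Its determinant preserves $\theta$ and is therefore constant.
\end{proof}

A \emph{reduction} of $c$ is a parallel subbundle $F\supseteq F(c)$ with $0<\rk F<N$. Its \emph{type} is the pair $(\rk F,c_1(F))$, and $\pi_F$ denotes the orthogonal projection onto it.

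\begin{lemma}\label{red}
Let $c_j\to c$ and let $F_j$ be a reduction of $c_j$. Along a subsequence, $\pi_{F_j}\to\pi_F$ locally uniformly off $\mathbf x$, where $F$ is a reduction of $c$ of the same type as the $F_j$. In particular only finitely many types occur in $K_R$, and $\rk F(c)$ is lower semicontinuous.
\end{lemma}
\begin{proof}
Make the projections converge at one point and use parallel transport. The limit is parallel for a continuous connection on $X$, so it extends over $\mathbf x$. It fixes $\Psi$. For large $j$ the bundles $F_j$ and $F$ are isomorphic outside small balls around $\mathbf x$, so they have the same $c_1$.
\end{proof}

\subsection{Tame perturbations}
Let $\VV(c)$ be the space of triples $(v',v'',v''')$ of the following kind: $v'$ is an $L^2$ section of $S^-\otimes F(c)$; $v''$ is the trace-free part, taken in $E_{-k}$, of an $L^2$ section of $\su(S^+)\otimes\mathfrak u(F(c))$; and $v'''\in\C$. If $\rk F(c)=N$ this is the whole $L^2$ target of $\FF$.

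\begin{definition}
A \emph{section} over a closed set $C\subset K_R$ is an equivariant assignment $c\mapsto\sigma(c)\in\VV(c)$ such that $\abs\sigma$ is uniformly bounded and $c_j\to c$ implies $\sigma(c_j)\to\sigma(c)$ in $L^2$. A \emph{tame perturbation} is such an assignment which is defined on all continuous configurations, and is smooth as a map $C^0\to C^0$, with all derivatives bounded on bounded sets.
\end{definition}

For a section $\sigma$ the function $\norm{\FF-\sigma}$ is lower semicontinuous on $C$. The derivative of a tame perturbation is a compact operator $L^8_1\to L^8$.

\begin{prop}\label{approx}
Let $\sigma$ be a section over $C$ with $\abs\sigma\leq b$ and $\norm\sigma\leq a$.
\begin{enumerate}
\item For every $\epsilon>0$ there is a tame perturbation $p$ such that $\norm{p-\sigma}<\epsilon$ on $C$, and such that $\abs p\leq b+1$ and $\norm p\leq a+2\epsilon$ everywhere.
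\item $\sigma$ extends to a section $\tilde\sigma$ over $K_R$ with $\abs{\tilde\sigma}\leq b$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider finite sums of expressions
\begin{equation}\label{elem}
\big(\phi\otimes e_1(c),\ \big(\gamma(i\zeta)\otimes(e_2(c)e_3(c)^*+e_3(c)e_2(c)^*)\big)_0,\ v\big)\ ,
\end{equation}
with $\phi\in\Gamma(S^-)$, $\zeta\in\Omega^2_+(X)$, $v\in\C$, and transported spinors $e_i$. Their values are dense in each $\VV(c)$. So each point of $C$ has a neighbourhood in $C$ on which one such sum is within $\epsilon$ of $\sigma$. By Proposition \ref{compact} we can patch finitely many of them with a partition of unity on $C$ consisting of smooth functions of finitely many test functions.

To each component of the result we apply, pointwise, a smooth radial $1$-Lipschitz map which is the identity on the ball of radius $b$ and is bounded by $b+1$. This truncation preserves $\VV(c)$ and does not increase the distance to $\sigma$. Finally we multiply by a cut-off function of the square of the $L^2$ norm. This proves (1).

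For (2), apply (1) successively to $\sigma$, $\sigma-p_1$, $\sigma-p_1-p_2,\dots$, with $\epsilon=2^{-j}$ at the $j$-th step. The series $\sum p_j$ converges uniformly in $L^2$ and equals $\sigma$ on $C$. Compose it with the pointwise radial retraction onto the ball of radius $b$.
\end{proof}

\section{$U(n)$ moduli spaces on arbitrary four-manifolds}

\subsection{The case $n\geq2$}
A large harmonic perturbation forces the spinor to be large, because the trace of the curvature is constrained by topology. For $n\geq2$ this is incompatible with Lemma \ref{proper}.

\begin{theorem}\label{empty}
Fix $n\geq2$, $v\in H^2(X;\Z)$ and $\eta_0\in\Omega^2_+(X;i\R)$. There is a constant $C_0$ such that
\[
M_{\s,F}(\tau,\eta_0+i\omega)=\emptyset
\]
for all $\tau\in[0,1]$, all bundles $F$ of rank $n$ with $c_1(F)=v$, and all harmonic self-dual forms $\omega$ with $\norm\omega>C_0$. As $c_2(F)$ is arbitrary, all Uhlenbeck strata are empty as well.
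\end{theorem}
\begin{proof}
Let $(A,\Psi)$ be a solution. Constants $C$ will not depend on it, nor on $\tau$, $\omega$ or $c_2(F)$. Put
\[
H_0=\gamma(\eta_0)\,\id\ ,\qquad H=\gamma(i\omega)\,\id\ ,\qquad T=\tfrac1n\gamma(\tr F_A^+)\,\id\ ,\qquad y=\norm\Psi_{L^4}^2\ .
\]
The curvature equation says that $\gamma(F_A^+)=P+T$ and $T=\tau Q+H_0+H$. Since $\omega$ is closed and self-dual, $\ip{T,H}$ is a fixed multiple of the cup product of $v$ and $[\omega]$. Hence $\abs{\ip{T,H}}\leq C\norm H$. From $\norm H^2=\ip{T-H_0-\tau Q,H}$ and $\norm Q\leq y$ we get
\begin{equation}\label{Hbound}
\norm H\leq C+\tau y\ .
\end{equation}
It follows that
\[
\tau\ip{T,Q}=\norm T^2-\ip{T,H_0}-\ip{T,H}\geq-\tfrac14\norm{H_0}^2-C\norm H\geq-C(1+\tau y)\ .
\]
On the other hand (\ref{weitz}) and Lemma \ref{proper} give
\[
0=\norm{\nabla_A\Psi}^2+\ip{\mathcal R\Psi,\Psi}+\norm P^2+\ip{T,Q}\geq\tfrac14y^2-Cy+\ip{T,Q}\ .
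\]
Multiplying by $\tau$ we find $(\tau y)^2\leq\tau y^2\leq C(1+\tau y)$. So $\tau y\leq C$, and (\ref{Hbound}) bounds $\norm\omega$.
\end{proof}

\begin{remark}
Such forms $\omega$ exist as soon as $b_2^+>0$, and this condition cannot be dropped. If $b_2^+=0$, every projectively anti-self-dual connection in $F$ gives a solution of (\ref{un}) with $\Psi=0$ for every $\eta$, after adjusting its central part.
\end{remark}

\subsection{The case $n=1$, cancellation of solutions}
Let $b_2^+\geq2$ and let $L$ be a line bundle. We regard the Seiberg-Witten invariant $SW(\s\otimes L)$ as the rational homology class of a regular moduli space in the space $\mathscr B^*$ of irreducible configurations modulo gauge. For $b_1=0$ it amounts to the usual integer. If it is non-zero, $c_1(\s\otimes L)$ is called a \emph{basic class}.

Even if $SW(\s\otimes L)=0$, the Bauer-Furuta invariant may prevent us from cancelling the solutions. That obstruction is torsion, and the variable $z$ serves to kill it. Let $D\subset\C$ be the closed unit disc.

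\begin{lemma}\label{euler}
Let $\Omega$ be a compact manifold with boundary and $V$ an oriented real vector bundle over it, with $\dim\Omega<2\rk V-2$. Let $f$ be a section of $V$ without zeros on $\partial\Omega$, whose relative Euler class vanishes rationally. Then there is an $m_0\geq1$ such that, for every positive multiple $m$ of $m_0$, the section $(f,z^m)$ of $V\oplus\C$ over $\Omega\times D$ agrees on the boundary with a nowhere vanishing section.
\end{lemma}
\begin{proof}
We use the relative stable cohomotopy Euler class, an element of the twisted stable cohomotopy group $\omega^0(\Omega,\partial\Omega;-V)$. It is multiplicative, and its Hurewicz image is the ordinary relative Euler class. In the stated range of dimensions it vanishes precisely when the section on the boundary has a nowhere vanishing extension \cite[Part II, \S4]{CJ}. The Hurewicz map is a rational isomorphism by Serre's theorem, so the class of $f$ has finite order $m_0$. The class of $z^m$ in $\omega^0(D,\partial D;-\C)=\Z$ is $m$. Hence the class of $(f,z^m)$ is the suspension of $m$ times that of $f$, which is zero.
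\end{proof}

Fix $\tau>0$ and $\eta$, and write the equations (\ref{un}) for $L$ as $f(a,\psi)=0$.

\begin{prop}\label{cancel}
Suppose that $f$ has no zero with $\psi=0$, and that $SW(\s\otimes L)=0$. Then for all positive multiples $m$ of some integer $m_L$ there is a gauge equivariant map $p_L$ such that
\[
(f(a,\psi),z^m)=p_L(a,\psi,z)
\]
has no solution. The map $p_L$ is uniformly bounded in $C^0$, is sequentially continuous from the weak $L^8_1$ topology to $C^0$, and vanishes when $\norm\psi$ is small.
\end{prop}
\begin{proof}
Write connections in Coulomb gauge as $a_0+h+\alpha$, with $h$ harmonic and $\alpha$ coexact. Then $f$ becomes an $S^1$-equivariant map between Hilbert bundles over the Picard torus. We use the $L^2_5$ norm on the fibre variable $x=(\alpha,\psi)$ and the $L^2_4$ norm on the target, and in this proof $\norm\cdot$ denotes these norms. We have $f=l+\nu$, where $l$ is fibrewise linear and Fredholm, and $\nu$ maps bounded sets to precompact sets. Preimages of bounded sets under $f$ are bounded \cite[Proposition 3.1]{BF}.

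The zero set is compact. It therefore lies in the interior of $\Omega_0$, where for suitable $\rho,\epsilon>0$ we put
\[
\Omega_j=\{\norm\alpha\leq\rho+j,\ \ \epsilon/(j+1)\leq\norm\psi\leq\rho+j\}\ ,\qquad j=0,1,2\ .
\]
By properness $\norm f\geq\delta>0$ on $\Omega_2\setminus\operatorname{int}\Omega_0$. For $j=1,2$ let $\beta_j$ be a smooth invariant cut-off function, equal to $1$ on $\Omega_{j-1}$ and supported in $\Omega_j$.

Choose a finite rank subbundle $V$ of the target, the sum of a trivial real and a complex bundle, which is transverse to $l$ and satisfies $\norm{(1-\pr_V)\nu}<\delta$ on $\Omega_2$. Put $U=l^{-1}(V)$ and
\[
f_t=f-t\beta_2(1-\pr_V)\nu\ ,\qquad t\in[0,1]\ .
\]
The zeros of all $f_t$ lie in the interior of $\Omega_0$. For $x\in\Omega_1$ we have $f_1(x)\in V$ if and only if $x\in U$.

Thus $f_1$ defines a section of an oriented bundle over the compact oriented manifold $\Omega=(U\cap\Omega_0)/S^1$, without zeros on the boundary. Its relative Euler class is dual to the class of a transverse zero set. The homotopy $f_t$, made transverse, shows that this class maps to $\pm SW(\s\otimes L)=0$ in $H_*(\mathscr B^*;\Q)$. Up to homotopy, $\Omega\subset\mathscr B^*$ is a linear inclusion of projective bundles over the torus. It is injective in homology by the Leray-Hirsch theorem, so the Euler class vanishes rationally. The difference $\dim\Omega-\rk V$ does not depend on $V$, so Lemma \ref{euler} applies if $V$ is large.

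We obtain a continuous equivariant map $g:U\times\C\to V\oplus\C$, supported in $(U\cap\Omega_0)\times D$, such that $(f_1,z^m)-g$ has no zero on $U\times\C$. Put
\[
p_0(x,z)=\big(\beta_2(x)(1-\pr_V)\nu(x),0\big)+\beta_1(x)\,g(\pr_Ux,z)\ .
\]
Then $(f,z^m)-p_0=(f_1,z^m)-\beta_1g$ has no zero. Indeed, outside $\Omega_1$ we have $\beta_1=0$ and $f_1\neq0$. A zero in $\Omega_1$ would lie in $U$, where $\beta_1g=g$. Note also that $p_0$ has precompact image.

Finally let $S_t$ be the fibrewise heat operator defined by $a_0+h$, and put $p_L(x,z)=p_0(S_tx,z)$. For $t>0$ this is defined on $L^8_1$ configurations and has the three properties stated last. Solutions of $(f,z^m)=p_L$ lie in $L^2_5$ by elliptic regularity. Suppose there were solutions $(x_t,z_t)$ for a sequence $t\to0$. They are bounded because $f(x_t)$ and $z_t^m$ are. Then the $l(x_t)$ lie in a compact set, so a subsequence of the solutions converges to some $(x,z)$. As $S_tx_t\to x$, the limit solves $(f,z^m)=p_0$, which is impossible. So any small $t$ will do.
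\end{proof}

\section{The circle action, removal of fixed points}

From now on we assume that $b_2^+(X)\geq2$, and that $w$ is \emph{coprime} to $N$, meaning that its pairing with some integral class is. We also assume that the metric is \emph{generic}, meaning that no non-torsion integral class is anti-self-dual \cite[\S4.3]{DK}. Then $(Nv-nw)^+\neq0$ for all $v\in H^2(X;\Z)$ and $0<n<N$. In particular there are no reducible instantons in any level.

For a line bundle $L$ let $Y_L\subset K_0$ be the set of unperturbed monopoles of all levels with $F(c)\cong L$. In the notation of \cite{Z} this is the union of the loci $M^{[L]}$ for the bundles $E_{-k}$. By Lemma \ref{red} the $Y_L$ are disjoint compact sets, and almost all are empty. We put
\[
Y=\bigcup_{SW(\s\otimes L)\neq0}Y_L\ .
\]

\subsection{Choice of the constants}
Since $b_2^+\geq2$, there is a harmonic self-dual form $\omega\neq0$ which lies on none of the countably many lines spanned by self-dual parts of rational classes. For a reduction $F$ of $c$ put
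\[
\omega_F=\big(0,(\gamma(i\omega)\otimes\pi_F)_0,0\big)\ .
\]
Suppose that
\begin{equation}\label{romega}
\FF(c)=r\,\omega_F\ ,
\end{equation}
and let $n=\rk F$. Taking the $F$-block, we see that $(A|_F,\Psi)$ solves (\ref{un}) with
\[
\tau=1-\tfrac nN\ ,\qquad\eta=\tfrac1NF_\theta^++(1-\tfrac nN)\,r\,i\omega\ .
\]

The constant in Theorem \ref{empty} depends on $c_1(F)$, and a large perturbation brings new types into play. The order of the following choices therefore matters. Let $\mathcal S$ be the finite set of types of reductions occurring in $K_0$. It does not depend on $m$.
\begin{enumerate}
\item For each line bundle $L$ with type in $\mathcal S$ and $SW(\s\otimes L)=0$, take $p_L$ from Proposition \ref{cancel}, with $\tau=1-\frac1N$, $\eta=\frac1NF_\theta^+$ and a common $m$. There is no zero with $\psi=0$ because $(Nc_1(L)-w)^+\neq0$. For all other $L$ put $p_L=0$.
\item For each type in $\mathcal S$ of rank at least two, use Theorem \ref{empty} to choose $r>0$ such that (\ref{romega}) has no solution with $F$ of this type.
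\item Let $b$ be a common bound for all $2\abs{p_L}$, for $\abs{r\omega_F}$ with $r$ from (2), and for $\abs{\omega_F}$. Put $R=b+2$.
\item For each type occurring in $K_R$ but not in $\mathcal S$, choose $r\in(0,1]$ such that (\ref{romega}) has no solution with $F$ of this type. This is possible: otherwise we could let $r\to0$, and Lemma \ref{red} would put the type in $\mathcal S$.
\end{enumerate}
We write $r_F$ for the number attached to the type of $F$.

\subsection{Induction on the rank}
Let $Z\subset K_R$ be the set of configurations which have a reduction, and let $Z^n=\{c\in Z\mid\rk F(c)\leq n\}$. By Lemma \ref{red}
\[
Z^0\subset Z^1\subset\dots\subset Z^{N-1}=Z
\]
are compact. Moreover, on $Z^n\setminus Z^{n-1}$ the projection $\pi_{F(c)}$ varies continuously in $L^2$, and the type of $F(c)$ is locally constant.

\begin{prop}\label{induction}
For $1\leq n\leq N-1$ there is a section $\sigma_n$ over $Z^n$ with $\abs{\sigma_n}\leq b$, vanishing on $Y$, such that the solutions of $\FF=\sigma_n$ in $Z^n$ are exactly the points of $Y$.
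\end{prop}
\begin{proof}
We put $\sigma_1=0$ on $Z^0$. If $F(c)\cong L$ is a line bundle, we evaluate $p_L=(p_L',p_L'',p_L''')$ at $(A|_{F(c)},\Psi,z)$ and put
\[
\sigma_1(c)=\big(p_L',\ \tfrac N{N-1}(p_L''\otimes\pi_{F(c)})_0,\ p_L'''\big)\ .
\]
The $L$-block of the equation $\FF=\sigma_1$ is $(f,z^m)=p_L$, and there are no solutions in $Z^0$. So the solution set is $Y$.

To check continuity let $c_j\to c$ in $Z^1$; we may pass to subsequences. If $\Psi=0$ then $\norm{\Psi_j}\to0$, and $\sigma_1(c_j)=0$ for large $j$. Otherwise we may assume $F(c_j)\cong F(c)\cong L$. The induced pairs $(a_j,\psi_j)$ have $F_{a_j}^+$, $\psi_j$ and $D_{a_j}\psi_j$ uniformly bounded. In suitable Coulomb gauges they therefore subconverge weakly in $L^8_1$ on all of $X$. Off $\mathbf x$ these gauges differ from those of Definition \ref{conv} by gauge transformations relating locally uniformly convergent connections. These subconverge to an isomorphism of the two limits, which has bounded derivative and so extends over $\mathbf x$. Equivariance, boundedness and continuity of $p_L$ now give $\sigma_1(c_j)\to\sigma_1(c)$ in $L^2$.

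Let $n\geq2$, and extend $\sigma_{n-1}$ to $\tilde\sigma$ by Proposition \ref{approx}. Let $\Xi$ be the set of triples $(c,F,t)$, where $c\in K_R$, $F$ is a reduction of $c$ of rank $n$, $t\in[0,1]$, and
\begin{equation}\label{interp}
\FF(c)=(1-t)\,\tilde\sigma(c)+t\,r_F\,\omega_F\ .
\end{equation}
By Lemma \ref{red} it is sequentially compact. By the choice of $r_F$ it contains no point with $t=1$.

We claim that $t=0$ whenever $(c,F,t)\in\Xi$ and $c\in Z^{n-1}$. In this case both $G_1=F\cap F(c)^\perp$ and $G_2=F^\perp$ are non-zero parallel subbundles. On $G_1\oplus G_2=F(c)^\perp$, the term $\mu_{0,0}(\Psi)$ and the second component of $\tilde\sigma(c)\in\VV(c)$ are multiples of the identity. We take the normalised traces of the curvature equation over $G_1$ and $G_2$ and subtract. These terms cancel, and there remains
\[
\frac{\tr F^+_{A|G_1}}{\rk G_1}-\frac{\tr F^+_{A|G_2}}{\rk G_2}=t\,r_F\,i\omega\ .
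\]
The harmonic part of the left hand side is $2\pi i$ times the self-dual part of a rational class. Since $r_F>0$, the choice of $\omega$ forces $t=0$.

Let $\delta(c)$ be the distance from $c$ to $Z^{n-1}$ in a metric on $K_R$, or $\delta=1$ if $Z^{n-1}$ is empty. Put
\[
\rho(u)=\sup\{t\mid(c,F,t)\in\Xi,\ \delta(c)\leq u\}\ ,\qquad\sup\emptyset=0\ .
\]
This function is non-decreasing. By compactness of $\Xi$ it is smaller than $1$, and by the claim it tends to $0$ as $u\to0$. Hence
\[
\hat\rho(u)=\min\Big\{1,\ u+\frac1u\int_u^{2u}\rho\Big\}\ ,\qquad\hat\rho(0)=0\ ,
\]
is continuous, and $\hat\rho(u)>\rho(u)$ for $u>0$.

We define $\sigma_n=\sigma_{n-1}$ on $Z^{n-1}$. On $Z^n\setminus Z^{n-1}$ we let $\sigma_n(c)$ be the right hand side of (\ref{interp}) with $F=F(c)$ and $t=\hat\rho(\delta(c))$. This is continuous along $Z^{n-1}$ because $t\to0$ there, and it is bounded by $b$. A solution of $\FF=\sigma_n$ outside $Z^{n-1}$ would give a point of $\Xi$ with $t>\rho(\delta(c))$, which is absurd.
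\end{proof}

\subsection{The perturbed moduli space}
It remains to pass from $Z$ to the whole configuration space. Choose countably many smooth functions of finitely many test functions, with values in $[0,1]$, whose common zero set in $K_R$ is $Y$. Their sum with rapidly decreasing positive weights is an invariant function $\lambda$ with values in $[0,1]$. It is smooth with derivatives bounded on bounded sets, it is continuous under $c_j\to c$, and $\lambda^{-1}(0)\cap K_R=Y$.

\begin{theorem}\label{main}
Let $b_2^+(X)\geq2$, let $c_1(E)$ be coprime to $N$, and let the metric be generic. For a suitable $m\geq1$ there is an equivariant perturbation $p$, defined in all levels, with the following properties.
\begin{enumerate}
\item It satisfies $\abs p\leq R-1$, and $c_j\to c$ implies $p(c_j)\to p(c)$ in $L^2$. For every $\delta>0$ it agrees on $\{\lambda\geq\delta\}$ with a tame perturbation. It vanishes on $Y$, and whenever $\norm\Psi$ is small.
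\item The solutions of $\FF=p$ in all levels form a compact space.
\item The fixed points of the circle action among these solutions are exactly the instantons and the points of the loci $Y_L$ with $SW(\s\otimes L)\neq0$. Elsewhere the action is free.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\sigma=\sigma_{N-1}$. Choose a smooth partition of unity $(\chi_j)_{j\geq0}$ on $(0,1]$, with $\chi_j$ supported in $J_j=[2^{-j-1},2^{-j+1}]$. The compact set $C_j=Z\cap\lambda^{-1}(J_j)$ misses $Y$. By lower semicontinuity $\norm{\FF-\sigma}\geq\epsilon_j$ on $C_j$, for some $\epsilon_j\in(0,2^{-j}]$. Let $p_j$ be given by Proposition \ref{approx} for $\sigma|_{C_j}$ and $\epsilon_j$, with $p_j=0$ if $C_j$ is empty. Put
\[
\bar p=\sum_j\chi_j(\lambda)\,p_j\ ,
\]
with $\bar p=0$ where $\lambda=0$. Then $\abs{\bar p}\leq b+1$. Since $\sigma$ vanishes on $Y$ we have $\sup\norm{p_j}\to0$, so $\bar p$ is continuous. On $Z\setminus Y$ we have $\norm{\bar p-\sigma}<\norm{\FF-\sigma}$, so $\FF\neq\bar p$ there.

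On $Z^0$ the first two components of $\bar p$ vanish, and there are no reducible instantons. By compactness there is an $s_0>0$ such that $\FF=t\bar p$ has no solution in $Z$ with $t\in[0,1]$ and $\norm\Psi\leq2s_0$. We obtain $p$ by multiplying $\bar p$ with a cut-off function of $\norm\Psi^2$ which is $0$ for $\norm\Psi\leq s_0$ and $1$ for $\norm\Psi\geq2s_0$.

Now (1) holds, and the solution set is closed in $K_R$, which gives (2). A fixed solution with $\Psi=0$ is an instanton with $z=0$. A fixed solution with $\Psi\neq0$ lies in $Z$, hence in $Y$.
\end{proof}

\begin{remark}
If one only wants to remove the loci of rank $n\geq2$, one takes all $p_L=0$ and lets $Y$ be the union of all $Y_L$. The same proof then works without the variable $z$.
\end{remark}

\section{What the cobordism says about the instanton invariants}

Put $\kappa=\kappa(E)=c_2(E)-\frac{N-1}{2N}w^2$ and $\Lambda=c_1(\s)+\frac2Nw$. The expected dimension of the instanton moduli space of $E$, and the complex index of $D_A$, are
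\[
d=4N\kappa-(N^2-1)(1-b_1+b_2^+)\ ,\qquad I=\tfrac N8\big(\Lambda^2-\operatorname{sign}(X)\big)-\kappa\ .
\]
In level $k$ they become $d-4Nk$ and $I+k$. We assume $I>0$. Since $b_2^+>0$, this can be arranged by the choice of $\s$.

\subsection{Construction of the cobordism}
By \cite{K} there are arbitrarily small holonomy perturbations $h$ such that the solutions of $\gamma((F_A^+)_0)=h(A)$ in all levels are irreducible and regular. These moduli spaces are oriented by a homology orientation of $X$. The term $h$ is a sum of self-dual forms tensored with holonomies along submersive families of loops. With sufficiently fast decay of the coefficients it is bounded, smooth on continuous connections, and continuous under $c_j\to c$.

We use polar coordinates $\Psi=s\Phi$, with $\norm\Phi=1$ and $s\geq0$, and write $c=(A,s\Phi,z)$ and $\hat c=(A,\Phi,z)$. For $\epsilon>0$ and a tame perturbation $q$ consider the equations
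\begin{equation}\label{blown}
\begin{split}
D_A\Phi&=s^{-1}p'(c)+\tfrac1{1+s}\,q'(\hat c)\ ,\\
\gamma((F_A^+)_0)-s^2\mu_{0,0}(\Phi)&=p''(c)+h(A)+\tfrac s{1+s}\,q''(\hat c)\ ,\\
z^m&=p'''(c)+\epsilon+\tfrac s{1+s}\,q'''(\hat c)\ .
\end{split}
\end{equation}
They make sense at $s=0$ because $p$ vanishes for small $s$.

Choose $\delta_0>0$ so small that $\lambda>2\delta_0$ on the unperturbed instantons, and that $K_R\cap\{\lambda\leq2\delta_0\}$ is a disjoint union of closed neighbourhoods of the non-empty sets $Y_L\subset Y$. If $Y$ is empty, this intersection is to be empty.

\begin{prop}\label{cob}
One can choose $h,\epsilon,q$ and $\delta\in(\delta_0,2\delta_0)$ so that the space $\WW$ of isomorphism classes of solutions of (\ref{blown}) with $\lambda(c)\geq\delta$ has the following properties. It is compact, and its points have no non-trivial automorphisms. Its part of level $k$ is an oriented manifold with boundary, of dimension $d+2I-1-(4N-2)k$. The boundary is the disjoint union of $\partial_0\WW=\{s=0\}$ and of pieces $\partial_L\WW\subset\{\lambda=\delta\}$, one for each non-empty $Y_L\subset Y$.
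\end{prop}
\begin{proof}
If $h,\epsilon,q$ are uniformly small, a solution has $c\in K_R$. Then $s$, $F_A^+$ and $D_A\Phi$ are bounded. So is $\Phi$, by Lemma \ref{bound}(2), and $\hat c$ lies in a fixed $K_{R'}$. The equations and the condition $\norm\Phi=1$ pass to limits. Hence the solutions with $\lambda\geq\delta_0$ form a compact space.

When $h,\epsilon,q$ are zero, all these solutions have $\rk F(\hat c)=N$. For $s>0$ this is Theorem \ref{main}, and for $s=0$ it holds because $A$ is irreducible. Moreover the solutions with $s=0$ have $\lambda>2\delta_0$. Both conditions are open, so by compactness they persist for uniformly small $h,\epsilon,q$.

Truncate a countable dense set of expressions (\ref{elem}) at all integer heights. This gives countably many tame perturbations whose values span a dense subspace of the $L^8$ target wherever $\rk F(\hat c)=N$. Let $q$ range over their sums with coefficients in a weighted $\ell^1$ space, with weights so large that the sums are tame. The equations (\ref{blown}), with $q$ as a further variable, are then transverse for $s>0$. Their restriction to $s=0$ is transverse too. There the last two equations are regular by the choice of $h$ and $\epsilon$, and $q'$ takes care of the first.

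Now apply the Sard-Smale theorem in each level, and choose $\delta$ to be a common regular value of $\lambda$. The dimension is the index minus one, for the circle. Up to compact terms, the linearised monopole equations are the sum of the instanton deformation operator and a complex linear operator. This gives the orientation.
\end{proof}

\subsection{Intersection numbers}
Let $\NN$ be the union of the perturbed instanton moduli spaces of all levels, or $\WW$, or one of its boundary pieces. It is a compact metric space, and its levels $\NN_k$ satisfy $\dim\NN_k\leq\dim\NN_0-(4N-2)k$. We recall the counting argument of \cite[\S9.2]{DK} and \cite{K}, in a form that applies to all these spaces.

We consider slant products $\mu_i=a_i/[\Sigma_i]$ of degree $d_i$, for $i=1,\dots,r$. The $\Sigma_i\subset X$ are points, oriented loops or oriented surfaces in general position. Each $a_i$ is a rational characteristic class, of positive degree at most $2N$, of the universal $PU(N)$ bundle. Over $\WW$ there is also a universal $U(N)$ bundle $\mathbb E$, and we allow the class $u=c_1(\mathbb E)/[\mathrm{pt}]$ as well. Only two surfaces can meet at a point. So there are neighbourhoods $U_i=\{\rho_i>0\}$ of the $\Sigma_i$, with $\rho_i\geq0$ continuous, such that
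\begin{equation}\label{loss}
\sum_{i:\,x\in U_i}d_i\leq4N-4\qquad\text{for all }x\in X\ .
\end{equation}

Let $\NN^{(i)}$ be $\NN$ with its metric enlarged so as to make $\int\rho_i\abs{F_A}^2$ continuous. Solutions converge strongly away from the bubble points, so convergence in $\NN^{(i)}$ means convergence without bubble points in $U_i$. The universal bundles of the different levels fit together over $\NN^{(i)}\times\Sigma_i$. Indeed, continuous local frames are obtained by averaging transported spinors (for instantons, holonomies) by parallel transport along short geodesics in $U_i$. Thus $\mu_i$ is a \v Cech class on $\NN^{(i)}$.

A \emph{representative} of $\mu_i$ is a closed set $V_i\subset\NN^{(i)}$, with a lift of $\mu_i$ to cohomology supported in $V_i$, which is given in each level by a locally finite rational cycle of codimension $d_i$. We require all intersections in all levels and their boundaries to be transverse.

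Representatives exist. The space $\NN^{(i)}$ is metrisable and finite-dimensional, so a multiple of $\mu_i$ is induced by a map to a finite skeleton of $K(\Z,d_i)$. Thicken the skeleton to an open subset of Euclidean space, and take the preimage of a dual cycle. To make the map smooth and transverse, start in the deepest level. In each level change it by a small amount which tends to zero at infinity, and extend the change by Tietze's theorem before treating the next level. In the same way one achieves transversality to any given representatives.

\begin{lemma}\label{count}
If $\dim\NN_0-\sum d_i\leq1$ then $\NN_0\cap V_1\cap\dots\cap V_r$ is compact. If $\NN$ has no boundary and $\dim\NN_0=\sum d_i$, the resulting number $\ip{\mu_1\cdots\mu_r,\NN}$ does not depend on the representatives.
\end{lemma}
\begin{proof}
Suppose a sequence in the intersection converges to level $k\geq1$. It has at most $k$ bubble points. By (\ref{loss}) the limit lies in all $V_i$ except some of total degree at most $(4N-4)k$. So it lies in a set of dimension at most $\dim\NN_0-\sum d_i-2k<0$, which is impossible.

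For the second statement apply the same count to $\NN_0\cap V_2\cap\dots\cap V_r$. It shows that no sequence in this set has a bubble point in $U_1$, and that the limits in lower levels form a set of dimension at most $d_1-2$. The closure in $\NN^{(1)}$ is therefore compact and has a fundamental class of degree $d_1$. The intersection number is the value of $\mu_1$ on this class, and so does not depend on $V_1$. Two systems of representatives are compared by passing, one index at a time, to a third system transverse to both.
\end{proof}

For the instanton moduli space and $\alpha=\mu_1\cdots\mu_r$ of degree $d$, this number is the polynomial invariant $\mathsf D_E(\alpha)$ of \cite{K,Cu}, see \cite[\S2.1]{DX}. The representatives used there, which depend only on the connection over $U_i$, are among those allowed here.

\subsection{The cobordism formula and the vanishing theorem}

\begin{theorem}\label{formula}
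Let $b_2^+(X)\geq2$, let $w$ be coprime to $N$, and let $I>0$. Then for every $\alpha$ of degree $d$
\[
m\,N^{I-1}\,\mathsf D_E(\alpha)=\pm\sum_L\ip{\alpha\,u^{I-1},\partial_L\WW}\ .
\]
The sum is finite. It involves only line bundles $L$ with $SW(\s\otimes L)\neq0$ for which $K=c_1(\s\otimes L)$ satisfies
\begin{equation}\label{window}
(K-\Lambda)^2\geq-\frac{8(N-1)}N\,\kappa\ .
\end{equation}
In particular, if $\mathsf D_E\neq0$, then for every $\s$ with $I>0$ there is a basic class $K$ satisfying (\ref{window}).
\end{theorem}
\begin{proof}
By Lemma \ref{count}, representatives of the factors of $\alpha u^{I-1}$ cut the top level of $\WW$ down to a compact one-dimensional chain. So the intersection numbers of the boundary pieces add up to zero.

To evaluate the term $\partial_0\WW$ we may use representatives of the factors of $\alpha$ which are pulled back from the instanton moduli spaces. Generic ones remain transverse after pulling back. They select finitely many instantons $A$, whose weighted count is $\mathsf D_E(\alpha)$. Over each of them, and each of the $m$ roots $z$ of $z^m=\epsilon$, lies the closed manifold
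\[
\{\Phi\mid D_A\Phi=q'(A,\Phi,z),\ \norm\Phi=1\}/S^1\ .
\]
All roots count positively. Deform $q'$ linearly to a complex linear map $q_0$ of finite rank such that $D_A-q_0$ is onto. The right hand sides stay bounded, so the solutions stay in a compact set. The manifold is therefore cobordant, in the projective space of all spinors, to $\mathbb P(\ker(D_A-q_0))=\mathbb{CP}^{I-1}$. There $\mathbb E$ restricts at a point of $X$ to $N$ copies of the Hopf bundle. So $u^{I-1}$ takes the value $\pm N^{I-1}$, with a sign independent of $A$ and $z$. This gives the left hand side.

It remains to check (\ref{window}) when $Y_L\neq\emptyset$. Then $E_{-k}\cong L\oplus G$ for some $k\geq0$. The $G$-block of the unperturbed equations shows that $G$ has a projectively anti-self-dual connection, so $\kappa(G)\geq0$. The Whitney formula gives
\[
\kappa-k=\kappa(G)-\frac N{2(N-1)}\Big(c_1(L)-\frac wN\Big)^2\ ,
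\]
and $K-\Lambda=2(c_1(L)-w/N)$.
\end{proof}

\begin{corollary}
Let $X$ be a closed connected oriented smooth four-manifold with $b_2^+(X)\geq2$. If all Seiberg-Witten invariants of $X$ vanish, then its $PU(N)$ instanton invariants vanish for every $N\geq2$ and every $w$. In particular this holds if $X$ has a metric of positive scalar curvature.
\end{corollary}
\begin{proof}
If $w$ is coprime to $N$, choose $\s$ with $I>0$. The sum in Theorem \ref{formula} is then empty. For general $w$ the invariants are defined by those of $X\#\overline{\mathbb{CP}}{}^2$, with $w$ shifted by the exceptional class so that it becomes coprime to $N$ \cite{K,DX}. The Seiberg-Witten invariants of this manifold vanish by the blow-up formula \cite{FS,OS}. The last statement follows from Witten's vanishing theorem for positive scalar curvature \cite{W}.
\end{proof}

\end{document}
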